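\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newenvironment{proof}{\noindent{\em Proof.}}{\par\hfill$\square$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ul}[1]{[\![\,#1\,]\!]}
\newcommand{\wk}{{3,\mathrm w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
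\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title{Derivation of the Maxey--Riley Equation\\ and of its Inertial Correction\\ from the Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a rigid sphere moving freely in a smooth, nonuniform flow of a Navier--Stokes liquid. We assume that the Reynolds numbers based on the slip velocity and on the ambient velocity gradient are small. We prove that the coupled problem has a strong solution for any prescribed number of turnover times of the flow, and that the velocity of the sphere is given by the Maxey--Riley equation up to an explicit error. The estimate is uniform in the density of the sphere, up to Stokes numbers of order one. We also identify the first correction, which is a memory force built from the Green tensor of the linearized equations. In a liquid otherwise at rest the results hold for all times, and the correction is the one predicted by Lovalenti and Brady.
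\end{abstract}

\section*{Introduction}
The motion of a small sphere carried by a viscous flow is usually computed from an equation obtained in 1983 by Maxey and Riley \cite{MR} and by Gatignol \cite{Gat}, who extended classical work of Boussinesq, Basset, Oseen and Fax\'en. To write it down, we take the radius of the sphere and the density and viscosity of the liquid equal to $1$. Let $U$ be the Navier--Stokes flow that would take place without the sphere, and let $Z=\partial_tU+U\cdot\nabla U$. Let $X(t)$ be the center of the sphere and $\ell=\dot X$. Denote by $U_B,Z_B$ the averages of $U,Z$ over the volume of the sphere, and by $U_S$ the average of $U$ over its surface. The equation reads
\begin{equation}\label{MR}
m_p\dot\ell=F+m_fZ_B-\tfrac12m_f(\dot\ell-\dot U_B)-6\pi\,(1+\partial_t^{1/2})(\ell-U_S),\qquad \ell(0)=U_S(0).
\end{equation}
Here $m_f=4\pi/3$, $m_p=\rho_pm_f$ is the mass of the (homogeneous) sphere, $F(t)$ is a given force, such as weight less buoyancy, and
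$$
\partial_t^{1/2}f(t)=\frac{d}{dt}\int_0^t\frac{f(\tau)}{\sqrt{\pi(t-\tau)}}\dd\tau .
$$
The last terms of \eqref{MR} are the added mass force, the Stokes drag and the Basset force. Expanding the averages gives the Fax\'en terms $\frac16\Delta U$ and $\frac1{10}\Delta U$.

Equation \eqref{MR} is meant to replace the following system, written in a frame translating with the sphere:
\begin{equation}\label{NS}
\begin{gathered}
\partial_tu+(u-\ell)\cdot\nabla u=\Delta u-\nabla p,\quad \Div u=0\quad\text{for }|x|>1,\\
u=\ell+\omega\times x\quad\text{on }S=\{|x|=1\},\\
m_p\dot\ell=F+\int_S\mathsf T x,\qquad \tfrac25m_p\dot\omega=\int_Sx\times\mathsf Tx,\qquad \mathsf T=\nabla u+(\nabla u)^\top-pI .
\end{gathered}
\end{equation}
The formal passage from \eqref{NS} to \eqref{MR} drops all convective terms from the equation for the disturbance $u-U$. These terms, however, dominate far from the sphere, and the times of interest are long enough for the disturbance to get there. Matched asymptotic expansions accordingly predict additional forces. Examples are Saffman's lift \cite{Saf}, the modified history force of Sano \cite{Sano} and of Lovalenti and Brady \cite{LB}, and the forces in linear flows computed in \cite{CMM}.

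On the rigorous side, \eqref{MR} has been studied as a given model \cite{FH,CS}. For the coupled problem it is known that shrinking bodies do not affect the limit flow \cite{HI,FRZ}. The result closest to ours is due to Bravin and Ne\v casov\'a \cite{BN}, who showed that the velocity of a light shrinking body tends to that of the ambient flow. That is the approximation $\ell\approx U$, whereas \eqref{MR} is a statement about the difference $\ell-U$. Expansions at small Reynolds number have been justified for steady flow past a fixed body \cite{FHW}, and decay and stability for a moving ball are treated in \cite{EMT,His}. To our knowledge, neither \eqref{MR} nor its unsteady corrections have been derived from \eqref{NS}.

The purpose of this paper is to give such a derivation. Let $\lambda$ measure the forces that make the sphere slip, and let $\gamma$ measure $\nabla U$; see \eqref{H1}. In our units these are the two Reynolds numbers that Maxey and Riley require to be small. We fix $K\ge1$ and assume $\gamma T\le K$, $\gamma\rho_p\le K$ and $\rho_p\ge1/K$. If $\delta=\lambda+\sqrt\gamma$ is small, we show that \eqref{NS} has a strong solution on $[0,T]$, and that the trajectory $Y$ predicted by \eqref{MR} satisfies
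\begin{equation}\label{res}
\sup_{[0,T]}|\dot X-\dot Y|\le C\,(\lambda\delta+\gamma\delta^{6/5}),\qquad C=C(K).
\end{equation}
The speed and the Reynolds number of the ambient flow are not restricted. The term $\lambda\delta$ in \eqref{res} cannot be improved. We prove that it is produced by the force
\begin{equation}\label{I}
\cI(t)=36\pi^2\int_0^t\Big[\cG(t,\tau)-\frac{2}{3\,(4\pi(t-\tau))^{3/2}}\,I\Big](\ell-U_S)(\tau)\dd\tau ,
\end{equation}
where $\cG(t,\tau)$ is the Green tensor, in the whole space, of the Navier--Stokes equations linearized at $U$, taken between the points $(X(\tau),\tau)$ and $(X(t),t)$. If $U=0$, there is no restriction on $T$, and \eqref{I} is the correction to the Basset force found formally in \cite{LB}. We treat only spheres released without slip, as in \cite{MR}, and we do not claim that the exponent $6/5$ is optimal.

Our method comes from Galdi's work \cite{Ga} on time-periodic flow around a body in prescribed translation. There, energy estimates control the flow near the body. A cut-off then leads to a Cauchy problem in the whole space, and a change of variable $x\mapsto x-x_0(t)$ removes the time-dependent part of the drift, so that the far field is bounded uniformly in time. In our problem the drift is unknown and depends also on $x$. We therefore use a separate translation for each point, along the fluid path through that point (Lemma \ref{L:cauchy}). Since periodicity is not available, the energy estimate does not close by itself, and we couple it to the far field by a splitting of frequencies in the spirit of Schonbek \cite{Sch}. The force is then computed by duality. Its recent history is tested against an explicit Stokes flow, and its remote history against the Green tensor.

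Section 1 contains the hypotheses and some known facts. In Section 2 we study the linear problems that we need. In Section 3 we prove existence and uniform bounds for \eqref{NS}. In Section 4 we derive the equation of motion, Theorem \ref{T}, and give two applications.

\section{Preliminaries}
We write $B$ and $B_2$ for the balls of radius $1$ and $2$ about the origin, and $\Omega=\R^3\setminus\overline B$. Averages over $B$ and $S$ are denoted by $\av{\cdot}_B$ and $\av{\cdot}_S$. The norms $\|\cdot\|_q$, $\|\cdot\|_{k,q}$ of $L^q$, $W^{k,q}$ and the scalar product $(\cdot,\cdot)$ of $L^2$ refer to $\R^3$, unless a domain is indicated. The quasi-norm of weak $L^3$ is $\|\cdot\|_\wk$. H\"older's inequality in Lorentz spaces gives
\begin{equation}\label{lor}
\int|f||g|\le C\|f\|_\wk\|g\|_{6/5}^{1/2}\|g\|_2^{1/2},\qquad
\int|f|^2|g|\le C\|f\|_\wk^2\|g\|_{2}^{1/2}\|g\|_6^{1/2}.
\end{equation}
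Functions of time are extended by zero outside their interval of definition. We write $*$ for convolution in time, a hat for the Laplace transform, and
$$
\ul f=\sup_{t}\Big(\int_t^{t+1}|f|^2\Big)^{1/2}.
$$
We often use, by summing over unit intervals, that $\int_\theta^\infty a^{-\sigma}|f(t-a)|\dd a\le C\theta^{1-\sigma}\ul f$ for $\sigma>1$, $\theta\ge1$, and similar bounds.

Let $P$ be the Helmholtz projector in $\R^3$, let $g_a$ be the kernel of $e^{a\Delta}$, and put $\alpha_q=\frac32(1-\frac1q)$. The Oseen tensor is defined by $\Gamma(\cdot,a)e=P(g_ae)$. It is even in $x$, and
\begin{equation}\label{Gam}
|\nabla^j\Gamma(x,a)|\le C_j(|x|^2+a)^{-(3+j)/2},\qquad \Gamma(0,a)=\tfrac23(4\pi a)^{-3/2}I .
\end{equation}
If $\phi$ is radial and $\tilde\phi(x)$ is its average over the ball of radius $|x|$, then, by solving $\Delta N=\phi$,
\begin{equation}\label{rad}
P(\phi e)=\tfrac23\phi\,e+(\phi-\tilde\phi)\Big(\tfrac13e-\frac{(e\cdot x)\,x}{|x|^2}\Big).
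\end{equation}

Let $H$ be the space of solenoidal fields in $L^2(\R^3)$ that are rigid motions on $B$, and let $V=H\cap W^{1,2}$. We give $H$ the scalar product $(f,g)_\rho=(f,g)_\Omega+\rho_p(f,g)_B$, with norm $\|\cdot\|_\rho$. The velocity $u$ in \eqref{NS} is always extended to $B$ by $\ell+\omega\times x$. We set
$$
m=m_p-m_f,\qquad M=m_f+\tfrac23m ,
$$
so that $m_f\le3M$, $|m|\le3M$ and $m_p\le\frac32M$.

The following hypotheses are in force throughout. We are given $K\ge1$, $\lambda,\gamma\in[0,1]$, $0<T<\infty$, $F\in L^\infty(0,T)$, and a solution $U\in C^1([0,T];W^{4,2})$ of the Navier--Stokes equations in $\R^3$, such that on $\R^3\times[0,T]$
\begin{equation}\label{H1}
\begin{gathered}
|\nabla U|+|\nabla^2U|+|\nabla Z|\le\gamma,\qquad |F-mZ|+|\nabla^2U|\le\lambda,\\
\gamma T\le K,\qquad\gamma\rho_p\le K,\qquad\rho_p\ge1/K .
\end{gathered}
\end{equation}
The initial velocity $u_0$ lies in $V$, and the initial disturbance $v_0=u_0-U(X(0)+\cdot\,,0)$ satisfies
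\begin{equation}\label{H2}
\|v_0\|_{1,2}+\|v_0\|_{3/2}\le K\gamma,\qquad\int_{|x|=r}v_0=0\quad\text{for all }r\ge1 .
\end{equation}
We put
$$
\eps=\lambda+\gamma,\qquad\delta=\lambda+\sqrt\gamma ,
$$
and exclude the trivial case $\delta=0$. {\em Constants, including those in $O(\cdot)$, depend only on $K$ and on the Lebesgue exponents involved.}

Condition \eqref{H2} expresses that the sphere is released without slip and without a previous wake. For $r=1$ it says that $\ell(0)=U_S(0)$. Such data exist for every $U$ and $X(0)$, if $K$ exceeds a numerical constant. Indeed, extend $U_S(0)-U(X(0)+\cdot\,,0)$ from $B$ to a solenoidal field $v_1$ supported in $B_2$, with $W^{1,2}$ norm at most a numerical multiple of $\gamma$. Let $\psi_0$ be the spherical mean of $v_1$ in $\Omega$, and zero in $B$. Then $\psi_0\in W^{1,2}$, and by \eqref{rad} we may take $v_0=v_1-\frac32P\psi_0$.

We now recall three facts. The first follows by multiplying $\varphi-\av\varphi_B$ by a cut-off function and correcting the divergence in $B_2\setminus\overline B$ with the Bogovskii operator \cite[Section III.3]{Gab}.

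\begin{lemma}\label{L:cut}
There is a linear map $\cC$ on solenoidal fields such that $\cC\varphi$ is solenoidal, vanishes outside $B_2$, equals $\varphi-\av\varphi_B$ on $B$, and
$$\|\cC\varphi\|_{k,q}\le C\|\nabla\varphi\|_{k-1,q,B_2},\qquad k=1,2,\quad1<q<\infty .$$
\end{lemma}

Let $A$ be the self-adjoint operator in $H$ defined by $(Af,\varphi)_\rho=(\nabla f,\nabla\varphi)$, $\varphi\in V$. A {\em strong solution} of \eqref{NS} on $[0,T']$ is a field $u\in W^{1,2}(0,T';H)\cap L^2(0,T';D(A))$ such that, with $\ell=\av u_B$,
\begin{equation}\label{weak}
(\partial_tu,\varphi)_\rho+(\nabla u,\nabla\varphi)+((u-\ell)\cdot\nabla u,\varphi)=F\cdot\av\varphi_B,\qquad\varphi\in V .
\end{equation}
The ball contributes nothing to the third term, because $\omega\times(\omega\times x)$ is orthogonal to rigid motions in $L^2(B)$.

\begin{lemma}\label{L:A}
We have $D(A)=\{f\in V:f|_\Omega\in W^{2,2}(\Omega)\}$. For $f\in D(A)$,
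$$
\|\nabla^2f\|_{2,\Omega}+\|f\|_\infty\le C(\|Af\|_\rho+\|\nabla f\|_2),
$$
and $(Af,\varphi)_\rho=-(\Delta f,\varphi)_\Omega$ if $\varphi\in H$ vanishes on $B$. For each $u_0\in V$, problem \eqref{NS} has a unique maximal strong solution. It is continuous with values in $V$, and it exists on $[0,T]$ unless $\|u(t)\|_{1,2}$ is unbounded.
\end{lemma}
The estimate is the one for the steady Stokes problem in $\Omega$ with rigid boundary values \cite[Lemma V.4.3]{Gab}, so its constant does not depend on $\rho_p\ge1/K$. For the local theory see \cite{CT}. For a ball it is the usual contraction argument, based on $\|(u-\ell)\cdot\nabla u\|_2\le C\|u\|_{1,2}^{3/2}(\|u\|_{1,2}+\|Au\|_\rho)^{1/2}$.

The last fact is the argument behind the weak $L^3$ estimates of Meyer \cite{Me} and Yamazaki \cite{Ya}.

\begin{lemma}\label{L:meyer}
Suppose that $\|f(a)\|_2+a^{1/2}\|\nabla f(a)\|_2\le n(a)\,a^{-3/4}$ for $a\ge\theta\ge1$, and that the integral of $n$ over each unit interval is at most $n_*$. Then $f_*=\int_\theta^\infty f(a)\dd a$ satisfies, for $L\ge1$,
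$$
\|f_*\|_\wk\le Cn_*,\qquad\|\nabla f_*\|_2\le C\theta^{-1/4}n_*,\qquad\|\nabla e^{L\Delta}f_*\|_2\le CL^{-1/4}n_* .
$$
\end{lemma}
\begin{proof}
Let $n_*=1$. The integral over $a<a_0$ has $L^2$ norm at most $Ca_0^{1/4}$. The integral over $a>a_0$ has Dirichlet norm, and hence $L^6$ norm, at most $Ca_0^{-1/4}$. The choices $a_0=\theta$ and $a_0=L$ give the last two bounds. Moreover $|\{|f_*|>s\}|\le C(a_0^{1/2}s^{-2}+a_0^{-3/2}s^{-6})$, and we take $a_0=s^{-2}$.
\end{proof}

\section{On the Linear Problems}
We begin with equation \eqref{MR} itself. Put $p(\zeta)=m_f\zeta+4\pi\sqrt\zeta+4\pi$. For $\beta\ge0$ define $k$, $\kappa_\beta$ and $\mu_\beta$ by
\begin{equation}\label{kern}
\hat k=\frac1{p(\zeta)},\qquad\hat\kappa_\beta=\frac1{p(\zeta+\beta^2)+\frac23m\zeta},\qquad
\hat\mu_\beta=p(\zeta+\beta^2)\,\hat\kappa_\beta=1-\tfrac23m\zeta\hat\kappa_\beta .
\end{equation}
We write $\kappa=\kappa_0$, so that $\kappa=\mu_0*k$. For a $C^1$ path $X$, we form the averages $U_B,U_S,Z_B$ along $X$, set $D=U_B-U_S$, and define
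\begin{equation}\label{Mdef}
\cM[X]=U_S+\kappa*\big[\tfrac23(F+m_fZ_B-m_p\dot U_B)+M\dot D\big].
\end{equation}

\begin{lemma}\label{L:MR}
{\rm(a)} The function $\kappa_\beta$ is positive and decreasing, $\kappa_\beta(0)=1/M$, and $\int_0^\infty\kappa_\beta\le1/(4\pi)$, with equality for $\beta=0$. The measure $\mu_\beta$ has total variation at most $5$.

{\rm(b)} Let $X$ and $\cF\in L^2(0,T)$ be given. Equation \eqref{MR}, with averages taken along $X$ and with $F+\cF$ in place of $F$, has exactly one solution in $W^{1,2}(0,T)$, namely $\ell=\cM[X]+\frac23\kappa*\cF$.

{\rm(c)} We have $|\cM[X]-\cM[Y]|(t)\le C\gamma\sup_{[0,t]}|X-Y|$. For each initial position, \eqref{MR} therefore determines a unique trajectory $Y$ on $[0,T]$, the solution of $\dot Y=\cM[Y]$.
\end{lemma}
\begin{proof}
The denominator of $\hat\kappa_\beta$ is $M\zeta+m_f\beta^2+4\pi+4\pi\sqrt{\zeta+\beta^2}$. It is holomorphic off $(-\infty,0]$, positive on $[0,\infty)$, and maps the upper half-plane into itself. Its reciprocal is thus a Stieltjes function, $\hat\kappa_\beta=\int_0^\infty(\zeta+s)^{-1}\dd\sigma(s)$ with $\sigma\ge0$ \cite[Chapters 2 and 7]{SSV}. Hence $\kappa_\beta(t)=\int e^{-st}\dd\sigma(s)$. Letting $\zeta\to\infty$ and $\zeta\to0$ gives its initial value and its integral. The measure $\mu_\beta$ consists of a mass $m_f/M$ at $0$ and the density $-\frac23m\kappa_\beta'$. This proves (a).

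In terms of $W=\ell-U_S$, the equation in (b) is
\begin{equation}\label{Weq}
M\dot W+4\pi(1+\partial_t^{1/2})W=\tfrac23(F+\cF+m_fZ_B-m_p\dot U_B)+M\dot D,\qquad W(0)=0,
\end{equation}
and it is solved by the Laplace transform. Finally, integration by parts gives
\begin{equation}\label{parts}
|M\kappa*\dot f|(t)\le3\sup_{[0,t]}|f| .
\end{equation}
Together with \eqref{H1}, this gives the estimate in (c). The last assertion follows by Picard iteration.
\end{proof}

Next we describe the Stokes flow created by giving a unit impulse to a sphere of density $1$. The reduction to a scalar heat equation is classical; for its planar version see \cite{EHL}. Moving the inversion contour to the negative axis, we find
$$
k(a)=\frac9{4\pi^2}\int_0^\infty\frac{e^{-sa}\sqrt s}{s^2+3s+9}\dd s .
$$
Consequently $k(0)=1/m_f$, $4\pi k$ is a probability density, and
\begin{equation}\label{k}
|k'(a)|\le Ca^{-1/2}(1+a)^{-2},\qquad k(a)=(4\pi a)^{-3/2}+O(a^{-5/2})\quad(a\ge1).
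\end{equation}
Let $\nu$ be the measure $1_B\dd x-\frac13\dd S$, which has total mass zero, and set
$$
\phi(a)=\frac1{m_f}e^{a\Delta}1_B+\int_0^ak'(s)\,e^{(a-s)\Delta}\nu\dd s,\qquad\cK(a)e=P(\phi(a)e).
$$

\begin{lemma}\label{L:K}
The tensor $\cK(a)$ is even in $x$ and equals $\frac23k(a)I$ on $B$. For solenoidal $\varphi\in W^{1,2}$,
\begin{equation}\label{Keq}
(\partial_a\cK e,\varphi)+(\nabla\cK e,\nabla\varphi)=m_fk'(a)\,e\cdot(\av\varphi_B-\av\varphi_S),\qquad(\cK(0)e,\varphi)=e\cdot\av\varphi_B .
\end{equation}
Furthermore,
\begin{equation}\label{Kest}
\begin{aligned}
\|\phi(a)\|_q&\le C(1+a)^{-\alpha_q}, &&1\le q\le\infty,\\
\|\nabla\phi(a)\|_q+(1+a)^{-1/2}\||x|\nabla\phi(a)\|_q&\le Ca^{-1/2}(1+a)^{-\alpha_q}, &&1\le q\le2,\\
\|\phi(a)-g_a\|_q&\le Ca^{-\alpha_q-1/2}, &&1\le q\le2,\ a\ge1 .
\end{aligned}
\end{equation}
For $q>1$ the same bounds hold with $\cK,\Gamma$ in place of $\phi,g$.
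\end{lemma}
\begin{proof}
We have $\partial_a\phi-\Delta\phi=k'\nu$ and $\phi(0)=1_B/m_f$, which gives \eqref{Keq}. Since $\widehat{k'}=\zeta\hat k-1/m_f=-3(1+\sqrt\zeta)\hat k$, the transformed equation is solved by $\hat\phi=\hat k$ in $B$ and $\hat\phi=\hat k\,|x|^{-1}e^{-(|x|-1)\sqrt\zeta}$ in $\Omega$. Hence $\phi=k$ on $B$, and the first assertion follows from \eqref{rad}.

For $s\le1$ we have $\|e^{s\Delta}\nu\|_q\le Cs^{-1/2}$ for all $q$, and $\|(1+|x|)\nabla e^{s\Delta}\nu\|_q\le Cs^{-3/4}$ for $q\le2$. For $s\ge1$ both norms are at most $Cs^{-\alpha_q-1/2}$, because $\nu$ has mass zero. With \eqref{k}, this gives \eqref{Kest} for $a\le2$. For $a\ge2$, the part $s<a/2$ of the integral defining $\phi$ is $O(a^{-\alpha_q-1/2})$ in these norms, and the part $s>a/2$ is $O(a^{-3/2})$. The term $e^{a\Delta}1_B/m_f$ obeys \eqref{Kest} by the usual heat kernel bounds.

To pass to $\cK$, note that $P$ and $[x_i,P]\partial_j$ are homogeneous Fourier multipliers of degree zero, so they are bounded in $L^q$ for $1<q<\infty$. For $q=\infty$ use \eqref{rad}.
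\end{proof}

We turn to the Cauchy problem. Let $b\in C([0,T];W^{2,\infty})$ be solenoidal with $|\nabla b|\le\gamma$, and put $\cB y=b\cdot\nabla y+y\cdot\nabla b$. Let $y(t)=\cE(t,\tau)f$ be the solution of
\begin{equation}\label{cauchy}
\partial_ty-\Delta y+P\cB y=0\quad\text{in }\R^3\times(\tau,T],\qquad y(\tau)=Pf .
\end{equation}
As a first order perturbation of the heat equation, this problem is well posed in $L^p$, $1<p<\infty$. What we need are bounds that do not depend on the size of $b$. From now on $a=t-\tau$ whenever $t$ and $\tau$ appear together.

\begin{lemma}\label{L:cauchy}
Let $i,j\in\{0,1\}$ and $1\le p\le q\le\infty$, with $p<\infty$ and $q>1$. Then
\begin{equation}\label{Epq}
\|\nabla^j\cE(t,\tau)\nabla^if\|_q\le Ca^{\alpha_p-\alpha_q-(i+j)/2}\|f\|_p .
\end{equation}
The same holds for the adjoint $\cE^*(t,\tau)$, and for $p=1$ one may take for $f$ a finite measure. Moreover,
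\begin{equation}\label{Equad}
\|\nabla^j\cE(t,\tau)\Div(f\otimes f)\|_2\le Ca^{-3/4-j/2}\|f\|_\wk^2 .
\end{equation}
\end{lemma}
\begin{proof}
For solenoidal $y$ we have $(I-P)(b\cdot\nabla y)=(I-P)(y\cdot\nabla b)$. Thus \eqref{cauchy} has the form
\begin{equation}\label{scalar}
\partial_ty+b\cdot\nabla y-\Delta y=\mathcal Ry,\qquad\|\mathcal Ry\|_p\le C\gamma\|y\|_p\quad(1<p<\infty).
\end{equation}
So does the adjoint equation, after reversing time and the sign of $b$.

Fix $(x,t)$ and let $x_0(s)$ solve $\dot x_0=b(x_0,s)$, $x_0(t)=x$. We make the change of variable of \cite{Ga}, setting $\tilde y(x',s)=y(x'+x_0(s),s)$.\footnote{Freezing a drift along its own flow is also a known device in parametrix constructions; see \cite{DM}.} Then
$$
\partial_s\tilde y-\Delta\tilde y=\widetilde{\mathcal Ry}-\Div(\tilde y\otimes\tilde b),\qquad\tilde b=b(x'+x_0,s)-b(x_0,s),\qquad|\tilde b|\le\gamma|x'| .
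$$
We evaluate Duhamel's formula for the heat equation, and its gradient, at $x'=0$. Since $|\nabla^jg_s|+|x'||\nabla^{j+1}g_s|\le Cs^{-j/2}g_{2s}$, we obtain
$$
|\nabla^jy(x,t)|\le Ca^{-j/2}\big(e^{2a\Delta}|Pf|\big)(x_0(\tau))+C\int_\tau^t(t-s)^{-j/2}\big(e^{2(t-s)\Delta}(\gamma|y|+|\mathcal Ry|)(s)\big)(x_0(s))\dd s .
$$
The maps $x\mapsto x_0(s)$ preserve volume, so we can take $L^q$ norms in $x$. For $j=0$ and $1<p=q<\infty$, Gronwall's lemma and $\gamma a\le K$ give $\|y(t)\|_p\le C\|f\|_p$. Inserting this on the right, we get \eqref{Epq} for $i=0$, $p>1$ and $\alpha_q-\alpha_p+j/2<1$. The last restriction is removed by writing $\cE(t,\tau)$ as a product over equal subintervals.

The same argument applies to $\cE^*$. Duality then gives the cases $i=1$ or $p=1$ with $j=0$, $q<\infty$, and one more composition gives the rest. Finally, \eqref{Equad} with $j=0$ follows from \eqref{lor} and the bounds for $\nabla\cE^*$. The case $j=1$ follows by composition.
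\end{proof}

Fix $t$ and a unit vector $e$, and let $\Psi(\tau)=\cE^*(t,\tau)(e\,\delta_{x=0})$. By \eqref{Epq},
\begin{equation}\label{Psi}
\|\nabla^j\Psi(\tau)\|_q\le Ca^{-\alpha_q-j/2},\qquad1<q\le\infty,\quad j=0,1 .
\end{equation}
Define the matrices
$$
\cG(t,\tau)e'=\big(\cE(t,\tau)(e'\delta_{x=0})\big)(0),\qquad\cH(t,\tau)=\cG(t,\tau)-\Gamma(0,a).
$$
Then $e\cdot\cG(t,\tau)e'=e'\cdot\Psi(0,\tau)$.

\begin{lemma}\label{L:green}
Suppose $|b(0,\cdot)|\le b_*\le1$, and let $x_0(\tau)$ be the path of $b$ with $x_0(t)=0$. Then
\begin{gather}
|x_0(\tau)|\le Cb_*a,\qquad\|\Psi(\tau)-\Gamma(\cdot-x_0(\tau),a)e\|_q\le C\gamma a^{1-\alpha_q}\quad(1<q\le\infty),\label{G1}\\
|\cH(t,\tau)|\le Ca^{-3/2}\min\{1,(\gamma+b_*^2)a\},\label{G2}\\
|\Psi(0,\tau)-\av{\Psi(\tau)}_B|+|\partial_\tau\av{\Psi(\tau)}_B|\le Ca^{-2}.\label{G3}
\end{gather}
Moreover, if $s,s'\ge0$, $\sigma=1+s+s'$ and $a\ge2\sigma$, then
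\begin{equation}\label{G4}
|\cH(t-s,\tau+s')-\cH(t,\tau)|\le C\sigma a^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
The bound for $x_0$ follows from $|\dot x_0|\le b_*+\gamma|x_0|$. The field $\Phi=\Gamma(\cdot-x_0(\tau),a)e$ has the same final value as $\Psi$. It solves the adjoint equation up to the projection of $(\nabla b)^\top\Phi-(b-b(x_0))\cdot\nabla\Phi$. By \eqref{Gam}, this residual has $L^p$ norm at most $C\gamma a^{-\alpha_p}$ for $p>1$. Duhamel's formula and \eqref{Epq}, with $p=\min\{q,2\}$, give \eqref{G1}.

Since $\Gamma$ is even, $|\Gamma(x_0,a)-\Gamma(0,a)|\le C|x_0|^2a^{-5/2}$. With \eqref{G1} and \eqref{Psi} this gives \eqref{G2}.

The first term in \eqref{G3} is at most $\|\nabla\Psi\|_\infty$. For the second, we average \eqref{scalar} over $B$ and write $\int_B\Delta\Psi$ as a surface integral. The result is at most $C(\|\nabla\Psi\|_\infty+\gamma\|\Psi\|_3)\le Ca^{-2}$. The forward solution $\cE(t,\tau)(e'\delta_{x=0})$ satisfies \eqref{G3} in the variable $t$, for the same reason. The two versions of \eqref{G3} imply \eqref{G4}.
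\end{proof}

\section{On the Solvability of the Nonlinear Problem}
Let $u$ be the strong solution on some interval $[0,T']$, $T'\le T$. In this section all suprema in time refer to that interval. Set
$$
b(x,t)=U(X(t)+x,t)-\ell(t),\qquad v=u-\ell-b,\qquad\xi=\av v_B=\ell-U_B,\qquad W=\av v_S=\xi+D .
$$
Thus $v$ is the disturbance. With this $b$, the matrix $\cG$ of Section 2 is the one in \eqref{I}. We have $\av b_B=-\xi$ and $\partial_t(b+\ell)=Z(X+x,t)-b\cdot\nabla b$. Hence \eqref{H1} gives
\begin{equation}\label{ZU}
|Z_B-\dot U_B|\le C\gamma(|\xi|+\lambda),\qquad|D|\le C\lambda ,
\end{equation}
and also $|\dot D|+\|\nabla\partial_tb\|_{\infty,B_2}\le C\gamma$ as long as $|\xi|\le1$. Put
$$
\cL_v(\varphi)=(\partial_tv+\cB v+v\cdot\nabla v,\varphi)+(\nabla v,\nabla\varphi).
$$
Subtracting the equation of $U$ from \eqref{weak}, we obtain
\begin{equation}\label{veq}
\cL_v(\varphi)+(\rho_p-1)(\partial_tu,\varphi)_B=F\cdot\av\varphi_B,\qquad\varphi\in V .
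\end{equation}

Our aim is to bound
$$
\mathsf V=\sup\|\nabla v\|_2+\ul{\|v\|_\wk+\|v\|_\infty}.
$$
In the next two lemmas we assume that
\begin{equation}\label{boot}
\delta\le\beta,\qquad\mathsf V\le\beta ,
\end{equation}
where $\beta$ is a small number. By Sobolev's inequality, $b_0(t):=b(0,t)$ then satisfies $|b_0|+|\xi|\le C\beta$.

We first separate the leading part of $v$. Let $G=F-m\dot U_B$ and $\Lambda=\sup|G|$, and define
$$
\psi(t)=\int_0^te^{-\beta^2a}\phi(a)\,(\mu_\beta*G)(t-a)\dd a,\qquad w=P\psi .
$$
The field $w$ is even in $x$ and constant on $B$. By \eqref{Keq} and \eqref{kern}, it is the strong solution, with $w(0)=0$, of
\begin{equation}\label{weq}
(\partial_tw+\beta^2w,\varphi)+(\nabla w,\nabla\varphi)=(\mu_\beta*G)\cdot\av\varphi_B,\qquad\varphi\in V,
\end{equation}
and
\begin{equation}\label{wB}
\av w_B=\tfrac23\kappa_\beta*G,\qquad\mu_\beta*G=G-m\,\partial_t\av w_B .
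\end{equation}
Integrating \eqref{Kest}, and using Lemmas \ref{L:MR}(a) and \ref{L:meyer}, we find
\begin{equation}\label{west}
\begin{gathered}
\|\nabla w\|_2+\|w\|_\infty+\|w\|_\wk\le C\Lambda,\qquad\|w\|_2+\||x|\nabla w\|_2\le C\Lambda\beta^{-1/2},\\
\|\psi\|_1\le C\Lambda\beta^{-2},\qquad\beta\|\psi\|_{4/3}+\|\nabla\psi\|_{4/3}\le C\Lambda\beta^{-1/4}.
\end{gathered}
\end{equation}
Testing \eqref{weq} with $\partial_tw$ on unit intervals then gives $\ul{\|\partial_tw\|_2}\le C\Lambda$.

Next let $z=-\cC b$, so that $\|z\|_{2,4}+\|z\|_{1,\infty}+\|\partial_tz\|_2\le C\gamma$. The remainder
$$d=v-w-z$$
has the regularity of a strong solution, and $u=U_B+w+d$ on $B$. Also $\|d(0)\|_{1,2}\le C\gamma$. From \eqref{veq}--\eqref{wB} we get
\begin{equation}\label{deq}
\cL_d(\varphi):=(\partial_td+\cB d-h,\varphi)+(\nabla d,\nabla\varphi)=-(\rho_p-1)(\partial_td,\varphi)_B,\qquad\varphi\in V,
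\end{equation}
where $h=h_0+h_1+h_2-v\cdot\nabla v$ and
$$
h_0=\Delta z-\partial_tz-\cB z,\qquad h_1=P(\beta^2\psi-b_0\cdot\nabla\psi),\qquad h_2=-(b-b_0)\cdot\nabla w-w\cdot\nabla b .
$$
Set $\eta=\gamma+\beta^{1/2}(\Lambda+\mathsf V)$. Since $\gamma\le\beta^2$, \eqref{boot} and \eqref{west} give
\begin{equation}\label{hest}
\|h_0\|_2\le C\gamma,\qquad\|h_1\|_2\le C\Lambda\beta,\qquad\|h_2\|_2\le C\Lambda\gamma^{3/4},\qquad\ul{\|h\|_2}\le C\eta .
\end{equation}
For a parameter $L\ge1$ we write
$$
N_0=\|d\|_{2,B},\quad N_1=\|\nabla d\|_2,\quad N_2=\|Ad\|_\rho,\quad J=\|\nabla e^{L\Delta}d\|_2,\quad\mathsf N=\sup N_1+\ul{N_2}.
$$
The first lemma is the energy estimate. It controls $d$ by its low frequencies.

\begin{lemma}\label{L:energy}
Assume \eqref{boot}. There are $c,C>0$, independent of $L$, such that if $\beta^2L\le c$, then
\begin{gather}
\mathsf N\le C(L\eta+\ul J),\label{N}\\
\ul{\|\partial_td+\cB d-h\|_2+\rho_p\|\partial_td\|_{2,B}}\le C(\mathsf N+\eta).\label{force}
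\end{gather}
\end{lemma}
\begin{proof}
Taking $\varphi=d$ in \eqref{deq} gives $\frac{d}{dt}\|d\|_\rho\le C(\gamma\|d\|_\rho+\|h\|_2)$. Since $\gamma T\le K$ and $\gamma\rho_p\le K$, it follows that
\begin{equation}\label{L2}
\gamma\|d\|_2\le C\eta .
\end{equation}
The field $b'=b+\xi+z$ is solenoidal, vanishes on $B$, and satisfies $|\nabla b'|\le C\gamma$. Hence
$$\cT d:=b'\cdot\nabla d-d\cdot\nabla b'=\curl(d\times b')$$
belongs to $H$ and vanishes on $B$. Put $n=\|h\|_2+\eta$ and $h'=h-\cB d+\cT d$. By \eqref{L2}, $\|h'\|_2\le C(n+\beta N_1)$. Equation \eqref{deq} becomes
\begin{equation}\label{deq2}
(\partial_td+\cT d+Ad,\varphi)_\rho=(h',\varphi),\qquad\varphi\in H .
\end{equation}
We deduce that
\begin{equation}\label{dt}
\|\partial_td+\cT d\|_2\le C(N_2+n+\beta N_1),\qquad\rho_p\|\partial_td\|_{2,B}\le C(N_2+N_1+n).
\end{equation}
For the second bound, take $\varphi\in V$ equal to the rigid motion $\partial_td$ on $B$, with $\|\varphi\|_{1,2}\le C\|\partial_td\|_{2,B}$, and use $(Ad,\varphi)_\rho=(\nabla d,\nabla\varphi)$. This proves \eqref{force}.

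Now take $\varphi=Ad$ in \eqref{deq2}. By Lemma \ref{L:A} and an integration by parts, in which $b'=0$ on $S$,
$$
|(\cT d,Ad)_\rho|=|(\cT d,\Delta d)_\Omega|\le C\gamma N_1^2+C\gamma\|d\|_2(N_2+N_1).
$$
Therefore
\begin{equation}\label{E1}
\frac{d}{dt}N_1^2+N_2^2\le C(n^2+\beta^2N_1^2+\eta N_1).
\end{equation}
Next take $\varphi=d-d_L$, where $d_L=(1-\cC)e^{L\Delta}d\in V$. We have $\|\varphi\|_2\le CL^{1/2}N_1$ and $\|\nabla d_L\|_2+\|d_L\|_{2,B}\le CJ$. Using \eqref{dt}, we get
$$
\frac{\rho_p}2\frac{d}{dt}N_0^2+N_1^2\le C(N_2+N_1+n)J+CL^{1/2}(N_2+n+\beta N_1)N_1 .
$$
For small $\beta^2L$ this yields, with some $C_1\ge1$,
$$
\rho_p\frac{d}{dt}N_0^2+N_1^2\le C_1L(N_2^2+n^2)+CJ^2 .
$$
We add $2C_1L$ times \eqref{E1}. For small $\beta^2L$, the quantity $E=2C_1LN_1^2+\rho_pN_0^2$ then satisfies
\begin{equation}\label{E2}
\dot E+C_1LN_2^2+\tfrac12N_1^2\le C(L^2n^2+J^2).
\end{equation}

Let $Q=L\eta+\ul J$. The integral of the right side of \eqref{E2} over a unit interval is at most $CQ^2$. Since $N_0\le CN_1$, we have $E\le C(L+\rho_p)N_1^2$, and Gronwall's lemma gives $E\le C(L+\rho_p)Q^2$. Considering separately the cases $\rho_p\le L$ and $\rho_p\ge L$, we conclude that $N_0\le CQ$.

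Finally, we move $\rho_p\frac{d}{dt}N_0^2$ to the right side of \eqref{E2}. By \eqref{dt} its modulus is at most $C(N_2+N_1+n)Q$. Thus
$$
2C_1L\frac{d}{dt}N_1^2+\tfrac12C_1LN_2^2+\tfrac14N_1^2\le C(L^2n^2+J^2+Q^2).
$$
Gronwall's lemma gives $N_1\le CQ$, and integration over unit intervals gives $\ul{N_2}\le CQ$.
\end{proof}

The second lemma controls the low frequencies by means of the Cauchy problem.

\begin{lemma}\label{L:far}
Under the assumptions of Lemma \ref{L:energy}, and with $C$ independent of $L$,
$$
\ul J\le CL^{-1/4}\mathsf N+C\eta,\qquad\ul{\|d\|_\wk}\le C(\Lambda+\mathsf N+\eta).
$$
\end{lemma}
\begin{proof}
If $\varphi\in W^{1,2}$ is solenoidal, then $\varphi-\cC\varphi$ is constant on $B$. So \eqref{deq} gives
$$
\cL_d(\varphi)=\cL_d(\cC\varphi)-m\,\partial_t\av d_B\cdot\av\varphi_B .
$$
By Lemma \ref{L:cut} and \eqref{force}, the right side has the form $(f+\Div\mathsf S,\varphi)$, where $f,\mathsf S$ vanish outside $B_2$ and $\ul{\|f\|_2+\|\mathsf S\|_2}\le C(\mathsf N+\eta)$. Hence
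$$
d(t)=\cE(t,0)d(0)+\int_0^t\cE(t,\tau)\,(h_*+h_1+h_2)(\tau)\dd\tau,\qquad h_*=h_0+f+\Div\mathsf S-v\cdot\nabla v .
$$
We divide this expression into four parts and apply Lemma \ref{L:cauchy} to each.

(i) Let $d'$ be the first term plus the contribution of $h_*$ from $a\le1$. Since $a^{-1/2}$ is integrable at zero, $\ul{\|d'\|_2}\le C(\mathsf N+\eta)$. Also $\|\nabla e^{L\Delta}d'\|_2\le L^{-1/2}\|d'\|_2$.

(ii) For the contribution of $h_*$ from $a\ge1$, we use \eqref{Epq} with $p=1$, and \eqref{Equad}. Lemma \ref{L:meyer} applies with $\theta=1$ and $n_*=C(\mathsf N+\eta)$, because $\mathsf V^2\le\eta$.

(iii) For the contribution of $h_1$ from $a\ge\beta^{-2}$, we use the $L^1$ bound for $\psi$. Lemma \ref{L:meyer} applies with $\theta=\beta^{-2}$ and $n_*=C\Lambda$. For $a\le\beta^{-2}$ we use $\|h_1\|_{4/3}\le C\Lambda\beta^{3/4}$, which gives
$$
\|\cE h_1\|_3\le C\Lambda\beta^{3/4}a^{-5/8},\qquad\|\nabla\cE h_1\|_2\le C\Lambda\beta^{3/4}a^{-7/8}.
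$$
Altogether, $h_1$ contributes at most $C\Lambda$ in weak $L^3$ and at most $C\Lambda\beta^{1/2}\le C\eta$ in the Dirichlet norm.

(iv) By \eqref{hest}, $h_2$ contributes at most $C\Lambda(\gamma T)^{3/4}\le C\Lambda$ in $L^3$ and at most $C\Lambda\gamma^{3/4}T^{1/2}\le C\eta$ in the Dirichlet norm.

Adding these bounds gives the estimate for $J$. They also give $\|d-d'\|_\wk\le C(\Lambda+\mathsf N+\eta)$ and $\|\nabla(d-d')\|_2\le C(\mathsf N+\eta)$. The latter implies $\|\nabla d'\|_2\le C(\mathsf N+\eta)$. With (i), this bounds $\ul{\|d'\|_3}$ by $C(\mathsf N+\eta)$.
\end{proof}

The two lemmas combine into the main result of this section.

\begin{proposition}\label{P}
If $\delta$ is smaller than a constant depending on $K$, the strong solution exists on $[0,T]$. The disturbance is a sum $v=w+q$ of solenoidal fields, where $w$ is even in $x$ and
\begin{equation}\label{P1}
\mathsf V+\sup\big(|b_0|+\|\nabla w\|_2+\|w\|_\wk\big)\le C\eps,\qquad\sup\|\nabla q\|_2\le C\delta^{3/2}.
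\end{equation}
Moreover, with $F_e=F-m\dot\ell$, there is a function $n_1(t)$ such that for all solenoidal $\varphi\in W^{1,2}$
\begin{equation}\label{P2}
|\cL_v(\varphi)-F_e\cdot\av\varphi_B|\le n_1\|\nabla\varphi\|_{2,B_2},\qquad\ul{F_e}+\ul{n_1}\le C\eps .
\end{equation}
\end{proposition}
\begin{proof}
Assume \eqref{boot}. Fix $L$ so large that \eqref{N} and Lemma \ref{L:far} give $\mathsf N\le C\eta$ for all small $\beta$. Then Lemmas \ref{L:far} and \ref{L:A} and \eqref{west} give $\mathsf V\le C(\Lambda+\eta)$.

To bound $\Lambda$, note that $|G|\le\lambda+C|m|\gamma(|\xi|+\lambda)$ by \eqref{ZU}, and that $\xi=\frac23\kappa_\beta*G+\av d_B$. Since $|m|\kappa_\beta\le3$, we obtain
$$
|\xi(t)|\le C(\lambda+\mathsf N)+C\gamma\int_0^t|\xi| .
$$
Gronwall's lemma and $|m|\gamma\le C$ give $\Lambda\le C(\lambda+\eta)$. Thus $\Lambda+\mathsf V\le C\eps+C\beta^{1/2}(\Lambda+\mathsf V)$. It follows that there are $\beta_0>0$ and $C_0\ge K$ such that \eqref{boot} with $\beta\le\beta_0$ implies $\Lambda+\mathsf V\le C_0\eps$.

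Now take $\beta=2C_0\delta$, with $\delta$ so small that $\beta\le\beta_0$. The quantity $\mathsf V$ depends continuously on $T'$ and tends to $\|\nabla v_0\|_2\le\beta/2$ as $T'\to0$. We have shown that $\mathsf V\le\beta$ implies $\mathsf V\le\beta/2$. So this bound persists on the whole interval of existence. The $L^2$ norm of $u$ stays bounded by the energy identity, and Lemma \ref{L:A} gives existence on $[0,T]$.

With $q=z+d$, \eqref{P1} follows from $\eta\le C(\gamma+\eps\delta^{1/2})\le C\delta^{3/2}$. By \eqref{wB} we have $F_e=\mu_\beta*G-m\,\partial_t\av d_B$, so $\ul{F_e}\le C\eps$ by \eqref{force}. Finally, \eqref{veq} gives
$$
\cL_v(\varphi)-F_e\cdot\av\varphi_B=\cL_v(\cC\varphi)=\cL_d(\cC\varphi)+(\partial_tw+\beta^2w,\cC\varphi)+(\nabla w,\nabla\cC\varphi).
$$
All terms on the right have been estimated above, and \eqref{P2} follows.
\end{proof}

\section{On the Equation of Motion of the Sphere}
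We keep the assumptions of Proposition \ref{P} and introduce
$$
F_*=F_e+\tfrac32m_f\dot D,\qquad r=W-\tfrac23\,k*F_* .
$$
Then $\ul{F_*}\le C\eps$. We shall see that $r$ measures the failure of \eqref{MR}. For $\theta\ge0$ let
$$
\mathsf H_\theta f(t)=\int_0^{\max\{t-\theta,0\}}\cH(t,\tau)f(\tau)\dd\tau ,
$$
so that $\cI=36\pi^2\mathsf H_0W$. Lemma \ref{L:green} applies with $b_*=C\eps$. By \eqref{G2} we have, for $\theta\ge1$,
\begin{equation}\label{Hest}
\begin{aligned}
|\mathsf H_0f|&\le C\delta\sup|f|, &\qquad|(\mathsf H_0-\mathsf H_1)f|&\le C\delta^2\sup|f|,\\
|\mathsf H_1f|&\le C\delta\ul f, &|(\mathsf H_1-\mathsf H_\theta)f|&\le C\delta^2\theta^{1/2}\ul f .
\end{aligned}
\end{equation}

\begin{lemma}\label{L:r}
We have $r=\mathsf H_1F_*+O(\eps\delta^{6/5})$, uniformly on $[0,T]$.
\end{lemma}
\begin{proof}
Fix $t$ and a unit vector $e$. Write $\cK$ for $\cK e$, and put $\mathsf Q=v\otimes b+b\otimes v+v\otimes v$. Since $\cK(a)$ is constant on $B$, \eqref{veq} gives $\cL_v(\cK(a))=\frac23k(a)\,e\cdot F_e$. Combining this with \eqref{Keq} for $\varphi=v$, we obtain
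\begin{equation}\label{id}
\frac{d}{d\tau}\Big[(v(\tau),\cK(a))+m_fk(a)\,e\cdot D(\tau)\Big]=\tfrac23k(a)\,e\cdot F_*(\tau)+(\mathsf Q(\tau),\nabla\cK(a)).
\end{equation}
At $\tau=t$ the bracket equals $e\cdot W(t)$. At $\tau=0$ it equals $m_fk(t)\,e\cdot W(0)=0$, by \eqref{H2}.

{\em The recent history.} Since $w$ is even and $\nabla\cK$ is odd, the tensor $w\otimes b_0+b_0\otimes w+w\otimes w$ does not contribute to $(\mathsf Q,\nabla\cK)$. What remains is at most
$$
|b_0|\,\|\nabla q\|_2\|\cK\|_2+\|q\|_6(\|v\|_6+\|w\|_6)\|\nabla\cK\|_{3/2}+2\gamma\int|v|\,|x|\,|\nabla\cK| .
$$
By \eqref{P1} and \eqref{Kest}, the first two terms are at most $C\eps\delta^{3/2}a^{-3/4}$. The third is at most $C\gamma a^{-1/2}\|v\|_6$ for $a\le1$. By \eqref{lor}, it is at most $C\gamma a^{-1/2}\|v\|_\wk$ for $a\ge1$. Hence, if $\delta^{-6/5}\le\theta\le\delta^{-6/5}+1$,
\begin{equation}\label{recent}
\int_{a\le\theta}|(\mathsf Q(\tau),\nabla\cK(a))|\dd\tau\le C\eps\big(\delta^{3/2}\theta^{1/4}+\delta^2\theta^{1/2}\big)\le C\eps\delta^{6/5}.
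\end{equation}
If $t\le\delta^{-6/5}+1$, the lemma follows from \eqref{id}, \eqref{recent} and \eqref{Hest}.

Otherwise, we choose $\theta$ in the above range so that $\|v(t_0)\|_\wk\le C\eps$ at $t_0=t-\theta$. We integrate \eqref{id} over $(t_0,t)$ and use \eqref{k} for $a\ge\theta$. This gives
\begin{equation}\label{r1}
e\cdot r(t)=(v(t_0),\cK(\theta))-e\cdot\int_0^{t_0}\Gamma(0,a)F_*(\tau)\dd\tau+O(\eps\delta^{6/5}).
\end{equation}

{\em Matching.} We replace $\cK(\theta)$ by $\Psi(t_0)$. Let $x_0=x_0(t_0)$ be as in Lemma \ref{L:green}, so that $|x_0|\le C\eps\theta$. By \eqref{lor}, \eqref{Kest} and \eqref{G1},
$$
|(v(t_0),\cK(\theta)-\Gamma(\cdot,\theta)e)|\le C\eps\theta^{-1},\qquad|(v(t_0),\Psi(t_0)-\Gamma(\cdot-x_0,\theta)e)|\le C\eps\gamma\theta^{1/2}.
$$
It remains to compare the values of $e^{\theta\Delta}v(t_0)$ at $x_0$ and at $0$. Since $e^{\theta\Delta}w$ is even, they differ by at most
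$$
|x_0|^2\|\nabla^2e^{\theta\Delta}w\|_\infty+|x_0|\,\|\nabla e^{\theta\Delta}q\|_\infty\le C\eps^3\theta^{1/2}+C\eps\delta^{3/2}\theta^{1/4}.
$$
Therefore
\begin{equation}\label{r2}
(v(t_0),\cK(\theta))=(v(t_0),\Psi(t_0))+O(\eps\delta^{6/5}).
\end{equation}

{\em The remote history.} Since $\Psi$ solves the adjoint of \eqref{cauchy},
$$
(v(t_0),\Psi(t_0))=(v_0,\Psi(0))+\int_0^{t_0}\big[\cL_v(\Psi)+(v\otimes v,\nabla\Psi)\big]\dd\tau .
$$
We use \eqref{Psi} on each term. The first is at most $\|v_0\|_{3/2}\|\Psi(0)\|_3\le C\gamma\theta^{-1}$. By \eqref{lor}, the quadratic integrand is at most $C\|v\|_\wk^2a^{-3/2}$, so it contributes $O(\eps^2\theta^{-1/2})$. By \eqref{P2}, replacing $\cL_v(\Psi)$ with $F_e\cdot\av\Psi_B$ costs $O(\eps\theta^{-1})$. Integration by parts and \eqref{G3} show that $\int_0^{t_0}\dot D\cdot\av\Psi_B\dd\tau=O(\eps\theta^{-1})$, so we may replace $F_e$ with $F_*$. By \eqref{G3} again, we may replace $\av\Psi_B$ with $\Psi(0,\tau)$ at the same cost. Hence
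\begin{equation}\label{r3}
(v(t_0),\Psi(t_0))=e\cdot\int_0^{t_0}\cG(t,\tau)F_*(\tau)\dd\tau+O(\eps\delta^{6/5}).
\end{equation}
From \eqref{r1}--\eqref{r3} we get $r(t)=\mathsf H_\theta F_*(t)+O(\eps\delta^{6/5})$, and \eqref{Hest} completes the proof.
\end{proof}

We next express the right side in terms of the slip velocity $W$.

\begin{lemma}\label{L:I}
We have $r=\frac23\,k*\cI+O(\eps\delta^{6/5})$, uniformly on $[0,T]$.
\end{lemma}
\begin{proof}
Let $\Pi=4\pi k$. Then $6\pi W=\Pi*F_*+6\pi r$. Here $|\Pi*F_*|\le C\eps$, and $|r|\le C\eps\delta$ by Lemma \ref{L:r}. From \eqref{Hest} we get
$$
\tfrac23\,k*\cI=\Pi*\mathsf H_0(6\pi W)=\Pi*\mathsf H_1(\Pi*F_*)+O(\eps\delta^2).
$$
Let $\cH_1(t,\tau)$ equal $\cH(t,\tau)$ for $a\ge1$, and zero otherwise. Since $\Pi$ is a probability density,
$$
\big[\Pi*\mathsf H_1(\Pi*F_*)-\mathsf H_1F_*\big](t)=\int_0^\infty\!\!\int_0^\infty\Pi(s)\Pi(s')\,j(s,s')\dd s\dd s',
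$$
where
$$
j(s,s')=\int_0^t\big[\cH_1(t-s,\tau+s')-\cH_1(t,\tau)\big]F_*(\tau)\dd\tau .
$$
Let $\sigma=1+s+s'$ and $a_0\ge2\sigma$. Using \eqref{G2} for $a\le a_0$ and \eqref{G4} for $a\ge a_0$, we find $|j|\le C\eps(\delta^2a_0^{1/2}+\sigma/a_0)$. If $\sigma\le\delta^{-4}$, we take $a_0=2\sigma^{2/3}\delta^{-4/3}$ and obtain $|j|\le C\eps\delta^{4/3}\sigma^{1/3}$. If $\sigma>\delta^{-4}$, the same bound follows from $|j|\le C\eps\delta$. By \eqref{k}, $\int\Pi(s)(1+s)^{1/3}\dd s$ is finite. So the double integral is $O(\eps\delta^{4/3})$, and we conclude by Lemma \ref{L:r}.
\end{proof}

We can now state and prove our main result.

\begin{theorem}\label{T}
For every $K\ge1$ there are $\delta_0,C>0$ with the following property. Assume \eqref{H1}, \eqref{H2} and $\delta=\lambda+\sqrt\gamma\le\delta_0$. Then problem \eqref{NS} has one and only one strong solution on $[0,T]$, and the following estimates hold for all $t\in[0,T]$.

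{\rm(a)} The trajectory $Y$ determined by the Maxey--Riley equation \eqref{MR} and $Y(0)=X(0)$ satisfies
$$
|\dot X(t)-\dot Y(t)|\le C\,(\lambda\delta+\gamma\delta^{6/5}).
$$

{\rm(b)} Let $\ell_{\cI}$ solve \eqref{MR}, with the averages taken along $X$ and with the force $\cI$ of \eqref{I} added to the right side. Then
$$
|\dot X(t)-\ell_{\cI}(t)|\le C\,(\lambda+\gamma)\,\delta^{6/5}.
$$
\end{theorem}
\begin{proof}
Existence and uniqueness follow from Proposition \ref{P} and Lemma \ref{L:A}. Since $W\in W^{1,2}(0,T)$ and $W(0)=0$, we may define $\cF\in L^2(0,T)$ by requiring that the true motion satisfy \eqref{Weq}. Then $\dot X=\cM[X]+\frac23\kappa*\cF$. Subtracting $\frac23m\dot W$ from both sides of \eqref{Weq}, we find
$$
m_f\dot W+4\pi(1+\partial_t^{1/2})W=\tfrac23\big(F_*+\cF+m_f(Z_B-\dot U_B)\big).
$$
Hence $r=\frac23k*\cF+O(\gamma\eps)$, by \eqref{ZU}. Lemma \ref{L:I} now gives $k*(\cF-\cI)=O(\eps\delta^{6/5})$. Since $\kappa=\mu_0*k$, and $\mu_0$ has total variation at most $5$,
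\begin{equation}\label{main}
\dot X=\cM[X]+\tfrac23\,\kappa*\cI+O(\eps\delta^{6/5}).
\end{equation}
By Lemma \ref{L:MR}(b), this is assertion (b).

To prove (a), write $F+m_fZ_B-m_p\dot U_B=(F-mZ_B)+m_p(Z_B-\dot U_B)$ in \eqref{Mdef}. Using \eqref{main}, \eqref{ZU}, \eqref{parts}, \eqref{Hest} and $m_p\kappa\le\frac32$, we obtain
$$
|W(t)|\le C\lambda+C\gamma\int_0^t|W|+C\delta\sup_{[0,T]}|W|+C\eps\delta^{6/5}.
$$
For small $\delta$, Gronwall's lemma gives $\sup|W|\le C(\lambda+\gamma\delta^{6/5})$. Inserting this into \eqref{Hest} and \eqref{main}, we get $|\dot X-\cM[X]|\le C(\lambda\delta+\gamma\delta^{6/5})$. By Lemma \ref{L:MR}(c),
$$
|\dot X-\dot Y|(t)\le C(\lambda\delta+\gamma\delta^{6/5})+C\gamma\int_0^t|\dot X-\dot Y| ,
$$
and Gronwall's lemma gives (a).
\end{proof}

Our first application concerns a small sphere in a fixed flow. We state it in unscaled variables, with the density and viscosity of the liquid equal to $1$.

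\begin{corollary}
Fix $K$, a gravity vector $\mathsf g$, and a Navier--Stokes flow $\mathsf U\in C^1([0,\mathsf T];W^{4,2})$. Consider a sphere of radius $R$ and density $\rho_p\in[K^{-1},KR^{-2}]$, whose rescaled initial data satisfy \eqref{H2} with $\gamma$ a fixed multiple of $R^2$. For small $R$, the motion is a strong solution on $[0,\mathsf T]$. The velocity of the sphere differs from the Maxey--Riley velocity by at most
$$c\,(\rho_pR^3+R^{11/5}),$$
where $c$ does not depend on $R$ or $\rho_p$.
\end{corollary}
\begin{proof}
In the units of the paper, $U(y,t)=R\,\mathsf U(Ry,R^2t)$, $F=mR^3\mathsf g$ and $T=\mathsf T/R^2$. After enlarging $K$, \eqref{H1} holds with $\gamma=c_1R^2$ and $\lambda=c_1(1+\rho_p)R^3$. Hence $\delta\le c_2R$. We apply Theorem \ref{T}(a) and divide by $R$ to return to unscaled velocities.
\end{proof}

The slip velocity predicted by \eqref{MR} is of order $(1+\rho_p)R^2$, and the Fax\'en term is of order $R^2$. Thus the error is of lower order than the slip over the whole range of densities. For bounded density it is of lower order than the Fax\'en term as well.

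The second application concerns a liquid otherwise at rest. It also shows that the term $\lambda\delta$ in Theorem \ref{T}(a) is sharp.

\begin{corollary}
Let $U=0$, $u_0=0$, $\rho_p\ge1/K$ and $\lambda=\|F\|_{L^\infty(0,\infty)}\le\delta_0$. Then the strong solution is global, and
$$
\sup_{t\ge0}\big|\ell-\tfrac23\,\kappa*(F+\cI)\big|\le C\lambda^{11/5},
$$
where
$$
\cI(t)=36\pi^2\int_0^t\big[\Gamma(X(t)-X(\tau),t-\tau)-\Gamma(0,t-\tau)\big]\ell(\tau)\dd\tau .
$$
If $F=6\pi\ell_0$ is constant, then Oseen's correction to the Stokes velocity holds in the form
$$
\limsup_{t\to\infty}\big|\ell(t)-\big(1-\tfrac38|\ell_0|\big)\ell_0\big|\le C\lambda^{11/5},
$$
whereas the solution of \eqref{MR} tends to $\ell_0$.
\end{corollary}
\begin{proof}
We may take $\gamma=0$, so $T$ is arbitrary. Since $b=-\ell(t)$, a single translation reduces \eqref{cauchy} to the Stokes system, and $\cG(t,\tau)=\Gamma(X(t)-X(\tau),a)$. The first assertion is then \eqref{main}.

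For constant $F$, Lemma \ref{L:MR}(a) gives $\frac23\kappa*F\to\ell_0$, and Theorem \ref{T}(a) gives $\limsup|\ell-\ell_0|\le C\lambda^2$. Put
$$
\cI_\infty=36\pi^2\int_0^\infty\big[\Gamma(a\ell_0,a)-\Gamma(0,a)\big]\ell_0\dd a .
$$
Since $\Gamma$ is even, \eqref{Gam} implies $|\nabla\Gamma(x,a)|\le C|x|(|x|^2+a)^{-5/2}$. Fatou's lemma, with the majorant \eqref{G2}, gives
$$
\limsup_{t\to\infty}|\cI(t)-\cI_\infty|\le C\lambda^3+C\lambda\int_0^\infty\frac{\lambda^3a^2\dd a}{(\lambda^2a^2+a)^{5/2}}\le C\lambda^3 .
$$
We compute $\cI_\infty$ by the Fourier transform, in polar coordinates about $\ell_0$:
$$
\cI_\infty=-9\,\ell_0\int_{-1}^1(1-s^2)\int_0^\infty\frac{|\ell_0|^2s^2}{\varrho^2+|\ell_0|^2s^2}\dd\varrho\dd s=-\frac{9\pi}4\,|\ell_0|\,\ell_0 .
$$
As $\frac23\int_0^\infty\kappa=1/(6\pi)$, the result follows.
\end{proof}

\end{document}
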